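\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\xx}{{\mathbf X}}
\newcommand{\HH}{{\ddot{\mathbf H}}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\newcommand{\sz}{{\mathsf z}}
\newcommand{\tW}{{\widetilde W}}
\newcommand{\tR}{{\widetilde R}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[1]{\vskip 7mm\pagebreak[3]{\bf #1}\par\nopagebreak}
\newcommand{\eop}{$\quad\square$}
\begin{document}

\begin{center}
{\large\bf RESIDUE CONSTRUCTION OF DOUBLE AFFINE HECKE ALGEBRAS FOR ARBITRARY CARTAN MATRICES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
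\end{center}

\begin{quote}\small
Ginzburg, Kapranov and Vasserot showed that the Cherednik algebra of a finite root system consists of the difference-reflection operators whose coefficients have prescribed poles, residues and zeros. We extend this theorem to the root system of an arbitrary generalized Cartan matrix, symmetrizable or not. The same three conditions, together with a growth condition, define an algebra. We prove that it contains commuting Cherednik operators, that its elements are exactly the series in Poincar\'e--Birkhoff--Witt normal form, and that it satisfies Cherednik duality. In particular, every Kac--Moody root system has commuting Macdonald operators.
\end{quote}

Let $W$ be the Weyl group of a generalized Cartan matrix $A$, and $\tW$ its semidirect product with the coweight lattice. For $A$ of finite type, [GKV, Theorem 1.8] identifies the algebra defined by residue conditions on $\tW$ with the double affine Hecke algebra [Ch1]. Later versions [BEG], [Ra], [Gr], [Cr], [Kl] treat spherical subalgebras, elliptic curves, the type $C^\vee C_n$, convolution algebras and Coulomb branches. They concern Coxeter groups and extended affine Weyl groups. If $W$ is infinite, there is no highest root and so no generator $s_0$, and an element of $\tW$ may have infinitely many inversions. Each half of the expected algebra is a Kac--Moody affine Hecke algebra [GG], [BKP], [BGR], completed in the manner of [Lo], [AH], [HM]. For affine $A$, parts of Macdonald theory go back to [Ch2], [EK].

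We reduce the residue conditions to rank one and obtain the second half by conjugation with an explicit operator $\Psi$. For symmetrizable $A$, this operator is a product ordered by rational slopes, of the kind familiar from wall-crossing [KS], [AG]. In general, slopes can be compared only along an edge of the Dynkin diagram. The comparison has monodromy around cycles, so no such order exists. We therefore unfold the diagram along the slopes and replace the ordered product by a twisted trace (\S5).

\sect{1. Main construction.}

{\bf 1.1.} Let $A=(a_{ij})_{i,j\in I}$ be any generalized Cartan matrix, with $I$ finite. Fix dual lattices $\xx,\xx^\vee$ and linearly independent families $\alpha_i\in\xx$ and $\alpha_i^\vee\in\xx^\vee$ with $\langle\alpha_i^\vee,\alpha_j\rangle=a_{ij}$. Write $R$ for the set of real roots and $Q_+,Q_+^\vee$ for the monoids spanned by the simple roots and coroots. Put $\Gamma=\xx\oplus\xx^\vee$ and $\Gamma_+=Q_+\oplus Q_+^\vee$.

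A subset of $\xx$ is {\it bounded} if it lies in a finite union of sets $\lambda-Q_+$; likewise for $\xx^\vee$ and $\Gamma$. A set $S$ is {\it $W$-bounded} if $WS$ is bounded. The Tits cones $\xx_+,\xx^\vee_+$ consist of the elements with bounded $W$-orbit, that is, of the conjugates of dominant elements. We often use {\it convexity}: if $\lambda$ lies between $\lambda_1$ and $\lambda_2$ on a real root string, then for each $w$ either $w\lambda\le w\lambda_1$ or $w\lambda\le w\lambda_2$.

Let $\kk$ be an algebraically closed field of characteristic zero. Fix $q,\zeta\in\kk^\times$ such that
\[\zeta\text{ is not a root of unity},\qquad q^2\notin\zeta^{\Z}.\tag{1.1.1}\]
Fix also a character $\chi:\xx^\vee\to\kk^\times$ with $\chi(\alpha_i^\vee)=q^{-2}$, and put
\[h=q-q^{-1},\qquad \beta(z)=\frac{hz}{1-z},\qquad c(z)=\frac{q^{-1}-qz}{1-z}.\]
Let $H$ be the Hecke algebra of $W$, with basis $T_w$ and $T_i-T_i^{-1}=h$. The coefficient of $1$ is a trace on $H$, with $\tr(T_{v^{-1}}T_w)=\delta_{vw}$.

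{\bf 1.2.} The group $\tW=W\ltimes\xx^\vee$ acts on $\xx\oplus\Z\delta$, the translations by $\tau^\mu\lambda=\lambda-\langle\mu,\lambda\rangle\delta$. An element $a=\alpha+n\delta$ of $\tR=R+\Z\delta$ is positive if $n>0$, or if $n=0$ and $\alpha>0$. Its reflection is $s_a=s_\alpha\tau^{n\alpha^\vee}$. We set $x^\delta=\zeta$.

Let $\cS$ be the ring of series $\sum c_\lambda x^\lambda$ with bounded support. Let $\cO\subset\cS$ consist of the series whose support $S$ has $wS$ bounded for each $w\in W$. A {\it denominator} is a product of factors $1-x^{-\alpha-n\delta}$, $\alpha\in R_+$, with finitely many factors for each $\alpha$. It lies in $\cO$ and is invertible in $\cS$. Let $\cM\subset\cS$ be the ring of quotients of elements of $\cO$ by denominators. The group $\tW$ acts termwise on $\cO$ and preserves denominators up to monomials, so it acts on $\cM$. We call $f\in\cM$ {\it regular along $a$} if it has a denominator with no factor $1-x^{\pm a}$.

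{\bf 1.3.} Let $\DD$ be the ring of series $\sum c_{\lambda\mu}x^\lambda\tau^\mu$ with bounded support, where $\tau^\mu x^\lambda=\zeta^{-\langle\mu,\lambda\rangle}x^\lambda\tau^\mu$. The same series with coefficients in $\kk[W]$ form a right $\DD$-module $\BB$.

An {\it operator} is a matrix $(D_{uv})_{u,v\in W}$ over $\DD$ whose columns $D[v]=\sum_u[u]D_{uv}$ lie in $\BB$ and are supported in one bounded set. Operators act on $\BB$ and form an algebra. The projections of the support to $\xx$ and $\xx^\vee$ are the {\it $x$-support} and the {\it $\tau$-support}. A family of operators is {\it summable} if it is supported in one bounded set and, in each column, each monomial occurs for only finitely many members.

Left multiplication by a formal sum $\sum_{g\in\tW}f_g[g]$, $f_g\in\cM$, has the matrix
\[D_{uv}=\sum_\mu{}^{u^{-1}}\!f_{u\tau^\mu v^{-1}}\cdot\tau^\mu .\tag{1.3.1}\]
We identify the sum with this matrix. Its $\tau$-support is $W$-stable.

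{\bf Definition 1.4.} Let $\HH$ be the space of sums $\sum f_g[g]$, $f_g\in\cM$, such that for all $g\in\tW$ and all positive $a\in\tR$:

(1.4.1) $(1-x^a)f_g$ is regular along $a$;

(1.4.2) $f_g+f_{s_ag}$ is regular along $a$;

(1.4.3) $f_g\in(1-q^2x^a)\cM$ if $g^{-1}a<0$;

(1.4.4) the matrix (1.3.1) is an operator.

The first three conditions are those of [GKV]. The space $\HH$ contains $X^\lambda=x^\lambda[1]$ for $\lambda\in\xx_+$, and the Demazure--Lusztig elements
\[T_i=[s_i]\,c(x^{-\alpha_i})-\beta(x^{-\alpha_i}),\]
which satisfy the relations of $H$. Let $\mathcal H$ be the Bernstein--Lusztig algebra [GG], [BGR]. It has basis $T_wy^\mu$ ($w\in W$, $\mu\in\xx^\vee$), contains $H$ and the group algebra of $\xx^\vee$, and satisfies
\[T_iy^\mu-y^{s_i\mu}T_i=h\,\frac{y^\mu-y^{s_i\mu}}{1-y^{-\alpha_i^\vee}}.\tag{1.4.5}\]
The $X^\lambda$ satisfy the same relation with denominator $1-X^{\alpha_i}$.

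{\bf Theorem 1.5.} {\it For every generalized Cartan matrix, $\HH$ is an algebra. It contains elements $Y^\mu$, $\mu\in\xx^\vee_+$, with the following properties.

{\rm(a)} $Y^0=1$, $Y^\mu Y^{\mu'}=Y^{\mu+\mu'}$, and the $Y^\mu$ satisfy {\rm(1.4.5)}.

{\rm(b)} $\HH$ is exactly the set of sums
\[\sum k_{\lambda\mu}Y^\mu X^\lambda,\qquad k_{\lambda\mu}\in H,\]
taken over $W$-bounded subsets of $\Gamma$. All such families are summable, and the $k_{\lambda\mu}$ are unique.

{\rm(c)} Let $\mathbb A\subset\kk$ be a subring containing $q^{\pm1}$, $\zeta^{\pm1}$ and the values of $\chi$. The matrix of the sum in {\rm(b)} has coefficients in $\mathbb A$ if and only if all $k_{\lambda\mu}$ lie in $\sum\mathbb AT_w$.}

{\bf Theorem 1.6.} {\it Let $\HH^\vee$ be the algebra of the dual root datum with parameters $q^{-1},\zeta^{-1}$. There is an isomorphism $\HH\to\HH^\vee$ with $T_i\mapsto T_i^{-1}$ and $Y^\mu\mapsto X^\mu$. The images of the $X^\lambda$ have properties {\rm(a)} and {\rm(b)} in $\HH^\vee$.}

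{\bf Corollary 1.7.} {\it The ring of $W$-invariant series $\sum c_\mu y^\mu$ with bounded support embeds in $\DD$. The image of such a series is a $W$-invariant difference operator with coefficients in $\cM$, equal to $\sum c_\mu\chi(\mu)\tau^\mu$ modulo negative powers of $x$.}

{\bf (1.8) Remarks.} (a) If $A$ is of finite type, then $\cO=\kk[\xx]$, condition (1.4.4) says that the sum is finite, and $W$-bounded sets are finite. For $\zeta$ transcendental over $\mathbb C$ and $\mathbb A=\mathbb C[\zeta^{\pm1}]$ we recover [GKV, Theorem 1.8]; see 6.7. Only the rank one case of that theorem is used below.

(b) By (c), the algebra can be specialized to parameters violating (1.1.1). We do not claim a residue description there. All series are formal, and analytic convergence is not discussed.

Theorems 1.5 and 1.6 and Corollary 1.7 are proved in section 6.

\sect{2. Reduction to rank one.}

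{\bf 2.1.} Fix $i\in I$. Put $\tW_i=\{1,s_i\}\ltimes\xx^\vee$, $\tR_i=\pm\alpha_i+\Z\delta$ and $\Gamma_i=\Z\alpha_i\oplus\Z\alpha_i^\vee$. The {\it components} of a series or matrix are its parts supported on the cosets of $\Gamma_i$. A component of a product of two series is a finite sum of products of components.

Let $\mathbf H_i$ be the space of finite sums $\sum_{g\in\tW_i}f_g[g]$, with coefficients in $\kk[\xx][(1-x^a)^{-1}:a\in\tR_i]$, which satisfy (1.4.1--3) for $a\in\tR_i$. It acts by $2\times2$ matrices on $\BB_i=\DD\oplus[s_i]\DD$.

For rank one computations we fix $\zeta^{1/4}$ and enlarge $\Gamma$ to $\Gamma+\frac12\Gamma_i=\frac12\Gamma_i\oplus\Gamma^\perp$, where $s_i$ fixes $\Gamma^\perp$. Put $T=T_i$, $X=x^{\alpha_i/2}$, $\pi=[\tau^{\alpha_i^\vee/2}s_i]$ and $Y=\pi T$. Then
\[TXT=X^{-1},\qquad T^{-1}YT^{-1}=Y^{-1},\qquad XY=\zeta^{1/2}YXT^2.\tag{2.1.1}\]
These elements generate the Cherednik algebra $\mathsf H$ of type $A_1$, with basis $T^\epsilon Y^mX^l$ ($\epsilon=0,1$; $m,l\in\Z$). It commutes with the monomials from $\Gamma^\perp$.

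The rank one case of [GKV, Theorems 1.4 and 2.5] reads: {\it $\mathbf H_i$ is an algebra, and it has a basis formed by those products of $T^\epsilon Y^mX^l$ and a monomial from $\Gamma^\perp$ which are supported in $\Gamma$.} In [GKV], $\zeta$ is a variable. The proofs apply unchanged, because by (1.1.1) the polar divisors are disjoint from each other and from the divisors in (1.4.3). Elements of $\tW_i$ of length zero preserve the conditions.

Let $W^i=\{u:us_i>u\}$. The summands $[u]\BB_i$, $u\in W^i$, divide an operator into $2\times2$ blocks. Let $\cA_i$ be the set of operators such that every component of every block lies in $\mathbf H_i$.

{\bf Lemma 2.2.} {\it $\cA_i$ is an algebra, closed under sums of summable families. If $D\in\cA_i$ and $D-1$ is supported in $-\Gamma_+\setminus\{0\}$, then $D^{-1}\in\cA_i$.}

{\sc Proof:} Consider the elements of $\mathbf H_i$ supported in a given coset of $\Gamma_i$ and in a given bounded set. Their $\tau$-supports are $s_i$-stable, so only finitely many $g$ occur. By (1.4.1--2), the poles of the $f_g$ are simple and lie in a fixed finite set. The expansions of $f_g$ and ${}^{s_i}\!f_g$ are bounded. So these elements form a finite-dimensional space, and finitely many coefficients determine each of them.

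Hence, in a summable family, a given component of a given block is nonzero for finitely many members. Likewise, in a block column of an element of $\cA_i$, a given component is nonzero in finitely many blocks. So the components of blocks of sums and products are finite sums of elements of $\mathbf H_i$. For the inverse use the geometric series.\eop

{\bf Lemma 2.3.} (i) {\it The components of $f\in\cM$ are expansions of rational functions with poles only along $\tR_i$. The components of ${}^{s_i}\!f$ are their $s_i$-transforms.}

(ii) {\it For $a\in\tR_i$, $f$ is regular along $a$, resp.\ divisible by $1-q^2x^a$, if and only if all its components are.}

(iii) {\it Let $f^u\in\cS$, $u\in W$, and let $\Delta$ be a denominator. Suppose that, for all $i$ and $u$, the components of $f^u$ and $f^{us_i}$ are rational and correspond under $s_i$, and those of ${}^{u^{-1}}\!\Delta\cdot f^u$ are Laurent polynomials. Then $f^u={}^{u^{-1}}\!f$ for some $f\in\cM$.}

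{\sc Proof:} The series whose support $S$ has $S\cup s_iS$ bounded form a ring. On it $s_i$ acts termwise, and components are Laurent polynomials. The part of a denominator with $\alpha\ne\alpha_i$ is invertible in this ring. This gives (i) and the `only if' part of (ii). If all components of an element of $\cO$ are divisible by $1-tx^{\alpha_i}$, $t\in\kk^\times$, then the quotient lies in $\cO$ by convexity. Applying this to a numerator of $f$ gives the converse.

In (iii), put $p^u={}^{u^{-1}}\!\Delta\cdot f^u$. Then $p^{us_i}={}^{s_i}p^u$ termwise, so $p^u={}^{u^{-1}}p^1$. As every $p^u$ has bounded support, $p^1\in\cO$. Take $f=p^1/\Delta$.\eop

{\bf Proposition 2.4.} {\it $\HH=\bigcap_i\cA_i$. In particular $\HH$ is an algebra, closed under sums of summable families.}

{\sc Proof:} Let $D=\sum f_g[g]$ satisfy (1.4.4). Its $(u,v)$-block is the matrix of $\sum_{g\in\tW_i}{}^{u^{-1}}\!f_{ugv^{-1}}[g]$. Each component is a finite sum, since the $\tau$-support is $W$-stable and bounded. Elements of $W^i$ preserve the signs of the roots in $\tR_i$, and $\tR=\bigcup_iW^i\tR_i$. So by Lemma 2.3(i, ii), $D$ satisfies (1.4.1--3) if and only if it lies in every $\cA_i$.

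It remains to show that any $D\in\bigcap\cA_i$ has the form (1.3.1). The components of $D_{uv}$ and $D_{us_i,vs_i}$ correspond under $s_i$. So the $\tau$-support $S$ of $D$ is $W$-stable, and meets each real coroot string in a finite set. Therefore
\[\Delta_\mu=\prod_{\alpha\in R_+}\ \prod_{n:\ \mu+n\alpha^\vee\in S}(1-x^{-\alpha-n\delta})\]
is a denominator, and ${}^w\Delta_\mu$ equals $\Delta_{w\mu}$ up to a monomial. By (1.4.1--2) in $\mathbf H_i$, the coefficient of $\tau^\mu$ in any entry of $D$, multiplied by $\Delta_\mu$, has polynomial components. For fixed $\mu$ and $v$, let $f^u$ be the coefficient of $\tau^{u^{-1}\mu}$ in $D_{u,vu}$. Lemma 2.3(iii) produces the required function $f_{\tau^\mu v^{-1}}$.\eop

{\bf Lemma 2.5.} {\it The operator $M:[v]\mapsto T_v[1]$ is invertible. The $(w,v)$-entry of $M^{\pm1}$ is a power series in the $x^{-\alpha_j}$ over $\Z[q^{\pm1}]$, with constant term $q^{\mp\ell(v)}\delta_{wv}$. It involves $x^{-\nu}$ only if $v^{-1}w$ is a product of at most $2\operatorname{ht}\nu$ simple reflections from the support of $\nu$.}

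{\sc Proof:} We have
\[T_j[w]=[s_jw]\,c(x^{-\gamma})-[w]\,\beta(x^{-\gamma}),\qquad\gamma=w^{-1}\alpha_j.\tag{2.5.1}\]
Both coefficients expand as power series. Pass from $v$ to $s_jv>v$, and put $t=v^{-1}w$. The first term leaves $t$ unchanged, and the second replaces it by $ts_\gamma$. If $\gamma<0$, then $ts_\gamma<t$, because $t\gamma>0$. If $\gamma>0$, then $\beta(x^{-\gamma})$ is divisible by $x^{-\gamma}$, and $s_\gamma$ is a product of fewer than $2\operatorname{ht}\gamma$ simple reflections from the support of $\gamma$. This proves the claims for $M$. The last property is preserved by matrix products, so the geometric series gives them for $M^{-1}$.\eop

{\bf 2.6.} We make two changes of coordinates.

First, using $M$, we regard $\BB$ as the space of series with coefficients in $H$. Then $H$ acts by left multiplication, and $\BB_i=H_i\otimes\DD$ with $H_i=\kk\oplus\kk T_i$. We may define $\cA_i$ using the summands $T_u\BB_i$. Indeed, the operator $[u]\xi\mapsto T_u\xi$ ($u\in W^i$, $\xi\in\BB_i$) lies in $\cA_i$, because each $T_u$ does. Its constant term is $q^{-\ell(u)}$ on the $u$-th summand, so it is invertible in $\cA_i$.

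Second, define a power series by $C(0)=1$ and $C(z/\zeta)=q\,c(z)C(z)$. Put
\[y^\mu=\chi(\mu)\,\mathbf C\tau^\mu\mathbf C^{-1},\qquad\mathbf C=\prod_{\alpha\in R_+}C(x^{-\alpha}).\]
Thus $y^\mu$ is $\chi(\mu)\tau^\mu$ times a power series over $\Z[q^{\pm1},\zeta^{\pm1}]$ with constant term $1$. The automorphism $\tau^\mu\mapsto y^\mu$ of $\DD$ over $\cS$ is the composite of two. One sends $\tau^{\alpha_i^\vee/2}$ to $\tau^{\alpha_i^\vee/2}c(x^{-\alpha_i})$ and fixes $\Gamma^\perp$. The other rescales by a character of $\Gamma/\Gamma_i$ and conjugates by $\prod_{\alpha\ne\alpha_i}C(x^{-\alpha})$. The components of this product are $s_i$-invariant polynomials, so the second automorphism, applied to matrix entries, preserves $\cA_i$.

From now on we expand in the monomials $y^\mu x^\lambda$. By the above, $\cA_i$ keeps its description, with $\mathsf H$ acting as follows. Put $\sx=x^{\alpha_i/2}$, $\sy=y^{\alpha_i^\vee/2}$ and $\phi(z)=T+\beta(z)$, so that $\phi(\sx^{-2})=[s_i]c(\sx^{-2})$. Then
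\[X^{-1}\cdot1=\sx^{-1},\qquad Y^{-1}\cdot1=T^{-1}\phi(\sx^{-2})\,\sy^{-1}.\tag{2.6.1}\]
These formulas determine the action, because $T^{-1}X^{-1}$ and $TY^{-1}$ are involutions which take $1$ to a second basis vector.

\sect{3. Rank one case.}

We regard $\BB_i=H_i\otimes\DD$ as a ring in which $T$ is central. Put
\[\bar\phi(z)=\phi(1/z)=T^{-1}-\beta(z),\qquad n(z)=\phi(z)\bar\phi(z)=c(z)c(1/z).\]
Define power series $\kappa$ and $\theta$ by
\[\kappa(0)=1,\qquad\kappa(z/\zeta)=n(z)\kappa(z),\qquad\theta(z)=\kappa(z)\,T\bar\phi(z).\]
For a slope $r=b/a\in[0,\infty]$ in lowest terms put $\sz_r=\zeta^{-ab/4}\sx^a\sy^b$. Set
\[\psi_r=\prod_{0<r'<r}\theta(\sz_{r'}^{-2}),\qquad\psi=\psi_\infty,\]
with the rational slopes $r'$ increasing from left to right.

{\bf Proposition 3.1.} {\it For each slope $r>0$ there is an invertible $Z_r\in\mathsf H$ with
\[T^{-1}Z_rT^{-1}=Z_r^{-1},\qquad Z_r\psi_r=\psi_r\sz_r.\]
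Moreover $Z_\infty=Y$, and $X^{-1}\psi=\psi\,T\bar\phi(\sy^{-2})\sx^{-1}$.}

{\sc Proof:} We use the substitutions behind Cherednik's $SL_2(\Z)$-action [Ch1]. To the interval $[0,\infty]$ attach the quadruple $(X,Y;\sx,\sy)$. Suppose a Farey interval carries a quadruple, denoted by the same letters. To its halves, separated by the mediant, attach
\[(X,\ \zeta^{-1/4}XY;\ \sx,\sz)\quad\text{and}\quad(\zeta^{1/4}YX,\ Y;\ \sz,\sy),\qquad\sz=\zeta^{-1/4}\sx\sy.\]
The relations (2.1.1) and $\sx\sy=\zeta^{1/2}\sy\sx$ are preserved, and $[r,r']$ receives the monomials $\sz_r,\sz_{r'}$. Consider vectors $\xi$ equal to $1$ plus terms of negative degree. For a given interval, call $\xi$
\begin{align*}
\text{\it initial}\quad&\text{if}\quad X^{-1}\xi=\xi\sx^{-1},\quad Y^{-1}\xi=\xi\,T^{-1}\phi(\sx^{-2})\sy^{-1};\\
\text{\it final}\quad&\text{if}\quad Y^{-1}\xi=\xi\sy^{-1},\quad X^{-1}\xi=\xi\,T\bar\phi(\sy^{-2})\sx^{-1}.
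\end{align*}

(i) {\it An initial vector is initial for the first half. A final vector for the second half is final.} This is immediate.

(ii) {\it If $\xi$ is final for the first half, then $\xi\theta(\sz^{-2})$ is initial for the second half.} The vector $\xi_1=\xi T\bar\phi(\sz^{-2})=X^{-1}\xi\sx$ satisfies $Y^{-1}\xi_1=\xi\sy^{-1}$. Hence $\zeta^{-1/4}X^{-1}Y^{-1}\xi_1=\xi_1\sz^{-1}$. Multiply both equations on the right by $\kappa(\sz^{-2})$, and use $\sy^{-1}\kappa(\sz^{-2})=n(\sz^{-2})\kappa(\sz^{-2})\sy^{-1}$.

(iii) {\it If $\xi$ is initial, there is a final vector $\xi'\in\xi\,(1+\sx^{-2}\sy^{-2}H_i[[\sx^{-2},\sy^{-2}]])$.} Put $u=\sx^{-2}$ and $\pi=TY^{-1}$. We have $\pi\xi=\xi\phi(u)\sy^{-1}$, $\pi(\xi\phi(u))=\xi\sy$, $T=\phi-\beta$ and $T\phi=n+h\phi/(1-u)$. For
\[\xi'=\xi\sum_{m\ge0}\bigl(f_m(u)+\phi(u)g_m(u)\bigr)\sy^{-2m},\]
the equation $Y^{-1}\xi'=\xi'\sy^{-1}$ therefore becomes
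\[g_0=0,\qquad g_{m+1}(\zeta u)=n(u)g_m(u)-\beta(u)f_m(u),\qquad f_m(u/\zeta)-f_m(u)=\frac{hg_m(u)}{1-u}.\]
There is a solution with $f_0=1$ and all other $f_m,g_m$ divisible by $u$.

It remains to compute $\xi''=X^{-1}\xi'\sx$. Write $\xi''=\xi'(p+Tp')$, with $p,p'$ Laurent series in $\sx^{-1},\sy^{-1}$. By (2.1.1), $YT^{-2}\xi''=\xi''\sy$, that is, $T^{-1}\xi''=\pi\xi''\sy$. This says
\[p=\sy^{-1}p\,\sy,\qquad p'-\sy p'\sy=hp.\]
So $p$ does not involve $\sx$, and $p'=-\beta(\sy^{-2})p$ is the only solution of the second equation. Thus $\xi''=\xi'T\bar\phi(\sy^{-2})p$. Now $X\xi=\xi\sx$ and $XT\xi=T^{-1}\xi\sx^{-1}$. Expand $X\xi''=\xi'\sx$ in the basis $\xi,T\xi$. The terms of degree one in $\sx$ give $p=1$, proving (iii).

Let $\xi$ be initial for $[r,r']$. We claim that $\xi\prod_{r<r''<r'}\theta(\sz_{r''}^{-2})$ is final. Call the total degree in the original $\sx^{-1},\sy^{-1}$ the depth, and let $m$ be the depth of $\sz_r^{-2}\sz_{r'}^{-2}$. For every $N$, the product agrees with some final vector modulo depth $\ge m+N$. For $N=0$ this is (iii). The inductive step follows from (i) and (ii), as both halves have larger $m$. The claim follows by continuity.

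By (2.6.1), $1$ is initial for $[0,\infty]$. By (i), (ii) and the claim, $\psi_{r'}$ is final for every Farey interval $[r,r']$. Every positive slope is such a right endpoint.\eop

\sect{4. Substitute for the longest element.}

In this section $B=(b_{dd'})_{d,d'\in J}$ is a generalized Cartan matrix, possibly infinite, with finitely many nonzero entries in each row. Roots, $W$ and $Q_+$ refer to $B$, and $H_B$ is its Hecke algebra. Write $z^\nu=x^{-\nu}$ and $z_d=z^{\alpha_d}$. Let $H_B[[z]]$ be the ring of all formal sums $\sum_{\nu\in Q_+}k_\nu z^\nu$, with the $z^\nu$ central. Let $\phi_d,\bar\phi_d,\theta_d$ be the series of \S3 with $T=T_d$ and $z=z_d$.

Let $\mathcal C_d$ be the set of $F\in H_B[[z]]$ which are supported on $Q_+\cap s_dQ_+$ and satisfy
\[\bar\phi_d\,F={}^{s_d}\!F\,\bar\phi_d.\tag{4.0.1}\]
Here $s_d$ acts on the monomials only. This is a closed subring containing $T_d$.

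Let $\phi_w$ be the element $[w]\prod c(z^\gamma)$ written in the basis $T_v$, and put $n_w=\prod n(z^\gamma)$. Both products are over the $\gamma>0$ with $w\gamma<0$. If $ws_d>w$, then $\phi_{ws_d}={}^{s_d}\phi_w\cdot\phi_d$ and $n_{ws_d}={}^{s_d}n_w\cdot n(z_d)$. Put
\[\Xi=\sum_w\tr(\phi_w)\,\phi_w/n_w,\qquad K=\prod_{\gamma\in R_+}\kappa(z^\gamma),\qquad\Theta=\Xi^{-1}K.\]
The sum converges by Lemma 2.5, applied to finite subdiagrams. It is defined over $\Z[h]$ and has constant term $1$. The functions $\tr(\phi_w)$ are essentially the deformed $R$-polynomials of [BN]. A geometric substitute for the longest element is given in [DLM].

{\bf Proposition 4.1.} {\it $\theta_d^{-1}\Theta\in\mathcal C_d$ for every $d$.}

{\sc Proof:} Write $s=s_d$. For a series $k$ with coefficients in $\kk\oplus\kk T_d$ put $\Xi(k)=\sum\tr(\phi_wk)\phi_w/n_w$. If $sw>w$ and $z=z^{w^{-1}\alpha_d}$, then (2.5.1) gives
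\[T_d\phi_w=\phi_{sw}-\beta(z)\phi_w,\qquad T_d\phi_{sw}=n(z)\phi_w-\beta(1/z)\phi_{sw},\qquad n_{sw}=n(z)n_w.\]
Summing over the pairs $\{w,sw\}$ and using $\tr(\phi_wT_d)=\tr(T_d\phi_w)$, we get $\Xi(T_d)=T_d\Xi$. Hence $\Xi(k)=k\,\Xi$.

Next put $F=\Xi\bar\phi_d$ and sum over the pairs $\{u,us\}$, $us>u$. We get $F=\sum F_u$, where
\[F_u=\tr(\phi_u)\,\phi_u\bar\phi_d/n_u+\tr({}^s\phi_u\cdot\phi_d)\,{}^s\phi_u/{}^sn_u.\]
The series $\phi_u$ and $n_u^{\pm1}$ are supported on $Q_+\cap sQ_+$. The terms of $F_u$ containing $\beta(z_d)$ add up to $\beta(z_d)({}^sE-E)$, with $E=\tr(\phi_u)\phi_u/n_u$. This is a divided difference, so $F_u$ is also supported on $Q_+\cap sQ_+$. Applying $s$, we find that ${}^sF_u$ is the sum of the terms $w=u$ and $w=us$ of $\Xi(\bar\phi_d)$. Therefore ${}^sF=\bar\phi_d\Xi$, and $F\in\mathcal C_d$.

The series $FT_d$ has constant term $1$, so its inverse lies in $\mathcal C_d$. Finally,
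\[\theta_d^{-1}\Theta=(FT_d)^{-1}\prod_{\gamma\ne\alpha_d}\kappa(z^\gamma)\in\mathcal C_d.\qquad\square\]

\sect{5. Unfolding the Cartan matrix.}

{\bf 5.1.} We return to $A$, and put $J=I\times\Q_{>0}$. For $d=(i,r)$, with $r=b/a$ in lowest terms, put
\[\gamma_d=(a\alpha_i,b\alpha_i^\vee)\in\Gamma_+,\qquad e_d=\zeta^{-ab}x^{-a\alpha_i}y^{-b\alpha_i^\vee}.\]
Let $d'=(j,r')$ with $a_{ij}\ne0$. Write $d\prec d'$ if $r|a_{ij}|<r'|a_{ji}|$. Say that $d$ and $d'$ are {\it joined} if $i\ne j$ and equality holds. In that case
\[s_i\gamma_{d'}=\gamma_{d'}-b_{dd'}\gamma_d\]
with $b_{dd'}$ a negative integer, and $b_{dd'}b_{d'd}=a_{ij}a_{ji}$. Put $b_{dd}=2$, and $b_{dd'}=0$ for all other pairs. This defines a matrix $B$ as in \S4, whose Coxeter diagram covers that of $A$.

If $A$ is symmetrizable, then $B$ is a disjoint union of finite diagrams, which can be ordered compatibly with $\prec$. Otherwise $\prec$ has cycles. We now define an `ordered product' $\Ord:H_B[[z]]\to\BB$ in both cases.

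{\bf 5.2.} If $d'\prec d$, define $\varrho(d,d')\in\Z$ by $e_{d'}e_d=\zeta^{\varrho(d,d')}e_de_{d'}$. Otherwise put $\varrho(d,d')=0$. Set
\[\Ord(z_{d_1}\cdots z_{d_m})=\zeta^{\sum_{l<l'}\varrho(d_l,d_{l'})}\,e_{d_1}\cdots e_{d_m}.\tag{5.2.1}\]
This is independent of the order of the factors, because $e_d$ and $e_{d'}$ commute when neither of $d,d'$ precedes the other.

Fix $i$. For a monomial $z^\nu$, put $m_r=\langle\alpha_{(i,r)}^\vee,\nu\rangle$, and let $\nu^\circ$ be the part of $\nu$ supported outside $\{i\}\times\Q_{>0}$. Then
\[\Ord(z^\nu)=e(\nu^\circ)\prod_r\sz_r^{-m_r},\tag{5.2.2}\]
where $r$ increases from left to right, and $e(\nu^\circ)$ is a multiple of a monomial from $\Gamma^\perp$ depending only on $\nu^\circ$. Indeed, if $a_{ij}\neq0$, a vertex $d'=(j,r')$ equals or is joined to exactly one $d=(i,r)$, and $e_{d'}$ is $\sz_r^{-b_{dd'}}$ times a multiple of a monomial from $\Gamma^\perp$. If $a_{ij}=0$, then $\gamma_{d'}\in\Gamma^\perp$. Arrange the factors of (5.2.1) by increasing $r$. Then all terms $\varrho(d_l,d_{l'})$ involving a vertex over $i$ vanish.

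{\bf Proposition 5.3.} {\it There is a linear map $\Ord:H_B\to H$, defined over $\Z[h]$, with $\Ord(1)=1$ and the following property. Let $k$ lie in the subalgebra generated by the $T_d$ for $d$ in a finite set $S$. Let $0\le r<r'\le\infty$, and suppose that no vertex $(i,r'')$ with $r<r''<r'$ lies in $S$ or is joined to $S$. Then
\[\Ord(T_{(i,r)}k)=\Ord(k\,T_{(i,r')}).\tag{5.3.1}\]
For $r=0$ the left side means $\Ord(k)T_i$, and for $r'=\infty$ the right side means $T_i\Ord(k)$.}

{\sc Proof:} {\it Step 1.} Order the group $\Lambda=\Q_{>0}\times\Z$ lexicographically. Every $r\in\Lambda$ has a successor $r^+$ and a predecessor $r^-$. A {\it step function} on $\Lambda$ is one which is constant on the pieces of a finite partition into intervals $[r,r')$ and two half-lines. If its values at $r$ and $r^-$ agree whenever both lie in a given interval, it is constant on that interval.

Make $I\times\Lambda=J\times\Z$ a disjoint union of copies of the diagram $J$, and identify $J$ with $J\times\{0\}$. In this proof, give each edge the Cartan entries of the edge of $A$ below it. This does not change $H_B$. The group $\Lambda$ now acts by translations on the diagram and on its root lattice $L$, which has basis $\alpha_{i,r}$.

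For fixed $i$ the reflections $s_{i,r}$ commute, and almost all of them fix a given vector. So $S_{i,r}=\prod_{r'\ge r}s_{i,r'}$ acts on $L$. Let $G$ be the group generated by all $S_{i,r}$. It contains each $s_{i,r}$. On any finite subset of $L$, an element of $G$ agrees with an element of the Weyl group; in particular it permutes the real roots. There is a homomorphism $G\to W$, $g\mapsto g_\infty$, with $S_{i,r}\mapsto s_i$, since $g\alpha_{j,r}$ projects to $g_\infty\alpha_j$ for large $r$. Translation gives an automorphism $\partial$ of $G$ with $\partial S_{i,r}=S_{i,r^+}$.

Let $\rho_g(j,r)$ be the root $g^{-1}\alpha_{j,r}$ translated back by $r$. It is a step function of $r$, equal to $\rho_1(j,r)$ for small $r$. Since $\rho_{\partial g}(j,r)=\rho_g(j,r^-)$, we have:
\[\text{if $g=w\,\partial g$ and $w$ fixes $\alpha_{j,r}$, then }\rho_g(j,r)=\rho_g(j,r^-).\tag{5.3.2}\]
In particular $\partial g=g$ implies $g=1$. So the map $g\mapsto g(\partial g)^{-1}$ is injective.

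{\it Step 2.} Write $\mathbf 1(\cdot)$ for an indicator function. As in [Dy], the Hecke algebra of $I\times\Lambda$ acts on both sides of $\kk[G]$:
\[T_d[g]=[s_dg]+h\mathbf 1(g^{-1}\alpha_d<0)[g],\qquad[g]T_d=[gs_d]+h\mathbf 1(g\alpha_d<0)[g].\]
Each bimodule axiom involves finitely many roots, so it follows from the case where $g$ is in the Weyl group. Let $\langle g|k|g'\rangle$ be the coefficient of $[g]$ in $k[g']$. It vanishes unless $gg'^{-1}$ lies in a finite subset, depending only on $k$, of the group $W_S$ generated by the $s_d$, $d\in S$. Define
\[\Ord(k)=\sum_{g\in G}\langle g|k|\partial g\rangle\,T_{g_\infty}.\tag{5.3.3}\]
By Step 1 the sum is finite and $\Ord(1)=1$. From now on we drop the index $i$ from $s_{i,r}$, $S_{i,r}$, $T_{i,r}$ and $\alpha_{i,r}$.

{\it Step 3: the case $r\ne0$.} For $r'\ne\infty$ the two sides of (5.3.1) are
\begin{gather*}
\sum_g\Bigl(\langle s_rg|k|\partial g\rangle+h\mathbf 1\bigl(\rho_g(i,r)<0\bigr)\langle g|k|\partial g\rangle\Bigr)T_{g_\infty},\\
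\sum_g\Bigl(\langle g|k|s_{r'}\partial g\rangle+h\mathbf 1\bigl(\rho_g(i,r'^-)<0\bigr)\langle g|k|\partial g\rangle\Bigr)T_{g_\infty}.
\end{gather*}
If $\langle g|k|\partial g\rangle\ne0$, then $\rho_g(i,\cdot)$ is constant on $[r,r')$ by (5.3.2). So the second terms agree. In the first term of the first line, replace $g$ by $s_r\sigma g$, where $\sigma=\prod_{r<r''<r'}s_{r''}$. It becomes $\langle\sigma g|k|\sigma s_{r'}\partial g\rangle$. This equals $\langle g|k|s_{r'}\partial g\rangle$, because $\sigma$ commutes with $W_S$ and fixes its roots.

For $r'=\infty$, the same argument turns the first line into
\[\sum_g\langle g|k|\partial g\rangle\Bigl(T_{s_ig_\infty}+h\mathbf 1(g_\infty^{-1}\alpha_i<0)T_{g_\infty}\Bigr)=T_i\Ord(k).\]

{\it Step 4: the case $r=0$.} Let $N$ be the map $[g]\mapsto k[\partial g]$, and $R_t$ right multiplication by $T_t$, $t\in\Lambda$. Let $F(t)$ be the sum of the diagonal entries of $R_tN$, the entry at $g$ being weighted by $T_{g_\infty}$. Expand $[\partial g]T_t$, and replace $g$ by $gS_t$ in the first term:
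\[F(t)=\sum_g\langle gS_t|k|(\partial g)S_t\rangle\,T_{g_\infty s_i}+h\sum_g\mathbf 1\bigl((\partial g)\alpha_t<0\bigr)\langle g|k|\partial g\rangle\,T_{g_\infty}.\]
Both sums run over a finite set $G_0$ independent of $t$. A coefficient $\langle wg|k|g\rangle$ depends only on $w$ and on the signs of $g^{-1}\gamma$ for finitely many roots $\gamma$. Also, $S_t$ changes the sign only of the roots $\pm\alpha_{t'}$, $t'\ge t$. So $F$ is a step function, and $F(t)=\Ord(k)T_i$ for large $t$.

We have $R_tN=NR_{t^-}$. The map $R_{t^-}$ preserves each plane spanned by $[g]$ and $[gs_{t^-}]$, and both vectors have the same weight. Comparing the traces of $NR_{t^-}$ and $R_{t^-}N$ plane by plane gives $F(t)=F(t^-)$. Hence $F$ is constant.

Now let $t$ be small. The diagonal entry of $R_tN$ at $g$ vanishes unless $g\in G_0\cup G_0S_t$, and then $\partial g$ fixes $\alpha_t$. By (5.3.2), the same is true of every $g$ contributing to $\Ord(kT_t)$. For such $g$ we have $[\partial g]T_t=T_t[\partial g]$. Therefore
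\[\Ord(k)T_i=F(t)=\Ord(kT_t)=\Ord(T_tk),\]
and Step 3, applied to $t<r'$, finishes the proof.\eop

Put $\Ord(kz^\nu)=\Ord(k)\Ord(z^\nu)$. Only finitely many $\nu$ give the same exponent in $\Gamma$, so this extends to $H_B[[z]]$. For $\xi\in\BB$, let $\underline\xi$ be the operator $kf\mapsto k\xi f$ ($k\in H$, $f\in\DD$). It commutes with $H$. Set
\[\Psi=\underline{\Ord(\Theta)},\qquad P_i=\underline{\psi},\]
where $\psi$ is the vector of \S3 for the index $i$.

{\bf Proposition 5.4.} {\it $\Psi P_i^{-1}\in\cA_i$ for every $i$.}

{\sc Proof:} Suppose first that $q^2\ne-1$. Then $T$ has distinct eigenvalues $\epsilon\in\{q,-q^{-1}\}$, with idempotents $p_\epsilon\in H_i$. A superscript $\epsilon$ will mean that $T$ is replaced by $\epsilon$.

No two vertices over $i$ are joined. So the $\theta_{(i,r)}$ commute, and $\theta_{(i,r')}\in\mathcal C_{(i,r)}$ for $r'\ne r$. By Proposition 4.1,
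\[\Theta=\Bigl(\prod_r\theta_{(i,r)}\Bigr)\Theta',\qquad\Theta'\in\bigcap_r\mathcal C_{(i,r)}.\]
Let $F$ be the part of $\Theta'$ with a fixed value of $\nu^\circ$. It is a polynomial, since its degree in $z_{(i,r)}$ is at most $-\langle\alpha^\vee_{(i,r)},\nu^\circ\rangle$. Choose $r_1<\dots<r_m$, $m\ge1$, including every $r$ such that $(i,r)$ occurs in $F$ or is joined to a vertex occurring in $F$.

Record monomials by their exponents $m_r$, as in (5.2.2). The equations (4.0.1) involve one variable each. So $F$ is a finite sum of terms $k\otimes f_1\otimes\dots\otimes f_m$, where the $f_l$ are Laurent polynomials and
\[T_{(i,r_l)}k=\epsilon_lk,\qquad kT_{(i,r_l)}=\epsilon'_lk,\qquad\bar\phi^{\epsilon_l}(\sz^{-2})f_l(\sz)=\bar\phi^{\epsilon'_l}(\sz^{-2})f_l(\sz^{-1}).\tag{5.4.1}\]
Put $\epsilon_0=\epsilon_1'$. By (5.3.1), $\Ord(k)\in p_{\epsilon_m}Hp_{\epsilon_0}$, and it vanishes unless $\epsilon'_l=\epsilon_{l-1}$ for all $l$.

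Further slopes can be added to the list. Their generators commute with $k$, so their left and right eigenvalues agree, and (5.3.1) forces these to equal the neighbouring ones. Hence, under $\Ord$, a factor $T_{(i,r)}$ to the left of $k$ acts as $\epsilon_l$ if $r_l\le r<r_{l+1}$; here $r_0=0$ and $r_{m+1}=\infty$. By (5.2.2), our term contributes to $\Ord(\Theta)$ the vector
\[\Ord(k)\,e(\nu^\circ)\,u_1\cdots u_m\,\psi^{\epsilon_m},\qquad u_l=\psi_{r_l}^{\epsilon_{l-1}}f_l(\sz_{r_l})\,(\psi_{r_l}^{\epsilon_l})^{-1}.\]

We may assume $\Ord(k)\ne0$. Put $Z=Z_{r_l}$ and $U_l=p_{\epsilon_{l-1}}f_l(Z)\in\mathsf H$. The relation in Proposition 3.1 gives
\[f(Z)T=Tf(Z^{-1})+h\,\frac{f(Z)-f(Z^{-1})}{1-Z^{-2}}.\]
Since $\bar\phi^\epsilon(z)=\epsilon-h/(1-z)$, equation (5.4.1) yields $U_lT=\epsilon_lU_l$, that is, $U_l=U_lp_{\epsilon_l}$. As $Z\psi_{r_l}=\psi_{r_l}\sz_{r_l}$, the operator $U_l$ sends the vector $p_{\epsilon_l}$ to $p_{\epsilon_{l-1}}u_l$. Therefore our term contributes to $\Psi P_i^{-1}$ the operator
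\[T_u\xi\ \longmapsto\ T_u\Ord(k)\cdot\bigl(e(\nu^\circ)U_1\cdots U_m\bigr)\xi,\qquad u\in W^i,\ \xi\in\BB_i.\]
Its blocks lie in $\mathbf H_i$. Only finitely many $\nu^\circ$ contribute to each coset of $\Gamma_i$. This proves the claim for $q^2\ne-1$.

In general, treat $h$ as an indeterminate. A component of a block of $\Psi P_i^{-1}$ has coefficients in $\kk[h]$, and by the above it is a combination of the basis in 2.1. The vector $T^\epsilon Y^mX^l\cdot1$ is $T^\epsilon\sy^m\sx^l$ plus lower powers of $\sx$. So the coefficients of this combination lie in $\kk[h]$, and we may specialize $h$.\eop

\sect{6. Cherednik algebra.}

Call an operator $\Psi$ {\it admissible} if it commutes with $H$, if $\Psi-1$ is supported on pairs with $\lambda<0$ and $\mu<0$, and if $\Psi P_i^{-1}\in\cA_i$ for all $i$. The operator of \S5 is admissible. Paragraphs 6.1--6.3 use only this property.

{\bf 6.1.} {\sc Proof of Theorem 1.5(a):} By Proposition 2.4, $\HH$ is an algebra. For $\mu\in\xx_+^\vee$, let $Y_0^\mu$ be left multiplication by $y^\mu$ on $\mathcal H=\bigoplus T_w\kk[\xx^\vee]$, extended $\DD$-linearly. It is an operator by (1.4.5) and convexity. Put
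\[Y^\mu=\Psi\,Y_0^\mu\,\Psi^{-1}.\]
The relations hold because $\Psi$ commutes with $H$.

Let $\mathcal H_i=H_i\otimes\kk[\xx^\vee]\subset\mathcal H$. The blocks of $Y_0^\mu$ are left multiplications by elements of $\mathcal H_i$. Since $Y\psi=\psi\sy$, conjugation by $P_i$ turns multiplication by $\sy$ into $Y$. It fixes $T$ and the monomials from $\Gamma^\perp$. So $P_iY_0^\mu P_i^{-1}\in\cA_i$. By Lemma 2.2, $\Psi P_i^{-1}$ is invertible in $\cA_i$. Hence $Y^\mu\in\cA_i$ for all $i$, and $Y^\mu\in\HH$.\eop

{\bf 6.2.} {\sc Summability and uniqueness in Theorem 1.5(b):} Let $\Sigma\subset\xx$ and $\Sigma^\vee\subset\xx^\vee$ be bounded sets, stable under subtraction of $Q_+$ and $Q_+^\vee$ respectively. Put $\Pi=\bigcap_ww\Sigma$ and $\Pi^\vee=\bigcap_ww\Sigma^\vee$. Every $W$-bounded set lies in some $\Pi\times\Pi^\vee$.

By convexity, $\Pi^\vee$ meets each simple coroot string in a finite symmetric interval. So for $\mu\in\Pi^\vee$ we have $y^\mu T_w\in\sum_{\mu'\in\Pi^\vee}Hy^{\mu'}$, and for fixed $w$ each $\mu'$ occurs for finitely many $\mu$. Hence the formal sums $a=\sum_{\mu\in\Pi^\vee}k_\mu y^\mu$ form an $H$-bimodule $\widehat{\mathcal H}$. Each of them defines an element $a(Y)=\sum k_\mu Y^\mu$ of $\HH$, supported in $(-Q_+)\times\Sigma^\vee$, with
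\[a(Y)\cdot k\equiv ak\quad\text{modulo negative powers of }x\qquad(k\in H).\tag{6.2.1}\]
As $X^\lambda[v]=[v]x^{v^{-1}\lambda}$, every family $a_\lambda(Y)X^\lambda$, $\lambda\in\Pi$, is summable, and its sum $D$ lies in $\HH$. If $\lambda$ is maximal with $a_\lambda\ne0$, then $a_\lambda$ is the coefficient of $x^\lambda$ in $D\cdot1$. This gives uniqueness.\eop

{\bf 6.3.} {\sc Existence in Theorem 1.5(b):} Let $D\in\HH$ be supported in $\Sigma\times\Sigma^\vee$. Its $\tau$-support is $W$-stable, so it lies in $\Pi^\vee$. Let $\lambda$ be maximal in the $x$-support, and let $a_w\in\widehat{\mathcal H}$ be the coefficient of $x^\lambda$ in $D\cdot T_w$. We claim that
\[\lambda\text{ is dominant, and }a_{us_i}=a_uT_i\text{ whenever }s_i\lambda=\lambda,\ u\in W^i.\tag{6.3.1}\]
A nonzero component of a block has the form $E=\sum_{|l|\le m}P_ib_lP_i^{-1}X^lx^{\lambda'}$. Here $b_l\in\mathcal H_i$, $s_i\lambda'=\lambda'$, and $b_m,b_{-m}$ are not both zero. The vectors $1$ and $\phi(\sx^{-2})\equiv T$ are eigenvectors of $X$ with eigenvalues $\sx$ and $\sx^{-1}$. So the highest power of $\sx$ in $E$ is $\sx^m$, with $m\ge0$, and its coefficients on these vectors are $b_m$ and $b_{-m}T$. Applying this to the components which involve $x^\lambda$ gives (6.3.1).

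Let $W_\lambda$ be the stabilizer of $\lambda$, and $W^\lambda$ the set of minimal representatives of $W/W_\lambda$. Consider
\[D'=\sum_{v\in W^\lambda}a_v(Y)\,X^\lambda\,T_{v^{-1}}.\]
By the Bernstein relation, $X^\lambda T_{v^{-1}}=\sum k_{v\lambda'}X^{\lambda'}$ with $W\lambda'\subset\lambda-Q_+$, so that $\lambda'\in\Pi$. Each $\lambda'$ occurs for finitely many $v$. Indeed, by Lemma 2.5 the vector $X^\lambda T_{v^{-1}}\cdot1$ is a combination of terms $[v^{-1}t]x^{t^{-1}v\lambda-\nu}$ with $\ell(t)\le2\operatorname{ht}\nu$. The condition $t^{-1}v\lambda-\nu\ge\lambda'$ leaves finitely many $\nu$, $t$ and $v$. Thus $D'$ is a sum as in 6.2, over weights $\lambda'\le\lambda$, and is supported in $(\lambda-Q_+)\times\Sigma^\vee$.

By Lemma 2.5 again, the coefficient of $x^\lambda$ in $X^\lambda\cdot T_w$ is $T_w$ for $w\in W_\lambda$, and zero otherwise. For $v,v'\in W^\lambda$ and $w\in W_\lambda$, the part of $T_{v^{-1}}T_{v'w}$ supported on $W_\lambda$ is $\delta_{vv'}T_w$, by the trace formula in 1.1. So by (6.2.1) and (6.3.1), the coefficient of $x^\lambda$ in $D'\cdot T_{v'w}$ is $a_{v'}T_w=a_{v'w}$. Hence $\lambda$ is not in the $x$-support of $D-D'$.

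Enumerate $\Sigma$ by decreasing height and repeat. Each weight $\lambda'$ receives contributions from finitely many $\lambda\ge\lambda'$. This gives the required expansion.\eop

{\bf 6.4.} {\sc Proof of Theorem 1.5(c):} Call a series or operator integral if its coefficients lie in $\mathbb A$. The changes of coordinates in 2.6 preserve this notion. Put $t=\Ord(K)\in\DD$; compare the twists by quadratic forms in [KS].

By the equation for $\kappa$, a substitution $z_d\mapsto\zeta^{m_d}z_d$, $m_d\in\Z$, multiplies $K$ by an integral series with constant term $1$. By (5.2.1), $\Ord(z^\nu K)=\Ord(z^\nu)\Ord(K')$, where $K'$ arises from $K$ by such a substitution. Thus
\[\Ord(z^\nu K)=\Ord(z^\nu)\Bigl(t+\sum_{\nu'>0}c_{\nu'}\Ord(z^{\nu'}K)\Bigr),\qquad c_{\nu'}\in\mathbb A.\]
Iteration converges and shows that $\Ord(FK)t^{-1}$ is integral for every integral $F$. Taking $F=\Xi^{-1}$, we get $\Psi=U\,\underline t$ with $U^{\pm1}$ integral. For a monomial $e\in\DD$ we have $te=e\Ord(K'')$, with $K''$ another such substitution. So $tet^{-1}$ is integral. Therefore $Y^\mu$ is integral, which gives the `if' part. The converse follows from (6.2.1), by descending induction on $\lambda$ in $D\cdot1$.\eop

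{\bf 6.5.} {\sc Proof of Theorem 1.6:} Identify $\BB$ with the corresponding space for the dual datum by $T_i\mapsto T_i^{-1}$, $x^\lambda\mapsto y^\lambda$, $y^\mu\mapsto x^\mu$. By the Bernstein relations, $Y_0^\mu$ becomes the dual $X^\mu$, and $X^\lambda$ becomes the dual $Y_0^\lambda$.

The equations satisfied by $\psi$ in Proposition 3.1 are the dual form of (2.6.1). So $P_i^{-1}YP_i$ and $P_i^{-1}XP_i$ are the dual $X$ and $Y$. The two block decompositions differ by an invertible matrix over $H_i$. Hence $P_i^{-1}\cA_iP_i=\cA_i^\vee$. The dual series $\kappa^\vee$ equals $(n\kappa)^{-1}$, since both satisfy the same difference equation. So $\theta^\vee=\theta^{-1}$. As the order of slopes is reversed, $P_i^\vee=P_i^{-1}$.

It follows that $\Psi^{-1}\cA_i\Psi=\cA_i^\vee$ for all $i$, and that $\Psi^{-1}$ is admissible for the dual datum. The map $D\mapsto\Psi^{-1}D\Psi$ is the required isomorphism.\eop

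{\bf 6.6.} {\sc Proof of Corollary 1.7:} The operator $F=\sum c_\mu Y^\mu$ commutes with $H$. Define $\varepsilon:\BB\to\DD$ by $[w]\mapsto(-1)^{\ell(w)}$. By (2.5.1), $\varepsilon T_i=-q^{-1}\varepsilon$. Hence $\varepsilon F=M_F\,\varepsilon$ with $M_F=\varepsilon(F\cdot1)$, and $F\mapsto M_F$ is a homomorphism. Formula (6.2.1) gives the leading term, and so injectivity.

For every $v$ we have $M_F=\sum_u(-1)^{\ell(u)+\ell(v)}F_{uv}$. Each component of this sum is finite, by the proof of Lemma 2.2. Comparing $v=1$ with $v=s_i$ shows that the components of $M_F$ are $s_i$-invariant. Now apply Lemma 2.3(iii) to the coefficients of $\tau^{u^{-1}\mu}$ in $M_F$, with the denominator $\Delta_\mu$ from Proposition 2.4.\eop

{\bf 6.7.} Finally, let $A$ be of finite type and $\mu$ dominant. Cherednik's operator for $\mu$ is $[\tau^\mu]$ times a product of factors $c(x^{-a})-[s_a]\beta(x^{-a})$ with $a\in R_+ +\Z\delta$, see [Ch1]. Its $x$-support lies in $\Sigma=-Q_+$, and it sends $1$ to a nonzero multiple of $y^\mu$ modulo negative powers of $x$. Here $\Pi=\{0\}$, so by 6.3 and (6.2.1) it is a scalar multiple of $Y^\mu$. Thus Theorem 1.5 reduces in finite type to the description of the Cherednik algebra in [GKV].

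\vskip 8mm
\centerline{\bf References}
{\small

[AG] F. Ambrosino, D. Gaiotto, Renormalization group flow in Schur quantization, arXiv:2503.16685.

[AH] R. Abdellatif, A. H\'ebert, Completed Iwahori--Hecke algebras and parahoric Hecke algebras for Kac--Moody groups over local fields, arXiv:1706.03519.

[BEG] V. Baranovsky, S. Evens, V. Ginzburg, Representations of quantum tori and double-affine Hecke algebras, arXiv:math/0005024.

[BGR] N. Bardy-Panse, S. Gaussent, G. Rousseau, Iwahori--Hecke algebras for Kac--Moody groups over local fields, arXiv:1412.7503.

[BKP] A. Braverman, D. Kazhdan, M. Patnaik, Iwahori--Hecke algebras for $p$-adic loop groups, arXiv:1403.0602.

[BN] D. Bump, M. Nakasuji, Casselman's basis of Iwahori vectors and Kazhdan--Lusztig polynomials, {\it Canad. J. Math.} {\bf 71} (2019).

[Ch1] I. Cherednik, {\it Double Affine Hecke Algebras}, LMS Lecture Note Series {\bf 319}, 2005.

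[Ch2] I. Cherednik, Difference-elliptic operators and root systems, arXiv:hep-th/9410188.

[Cr] D. Crisan, Convolution algebras associated to representations, arXiv:2606.19783.

[DLM] D. Davis, I. Losev, C. Morton-Ferguson, A bar operation on the double affine Hecke algebra, arXiv:2609.23866.

[Dy] M. Dyer, Hecke algebras and shellings of Bruhat intervals II: twisted Bruhat orders, {\it Contemp. Math.} {\bf 139} (1992).

[EK] P. Etingof, A. Kirillov, Jr., On the affine analogue of Jack and Macdonald polynomials, {\it Duke Math. J.} {\bf 78} (1995).

[GG] H. Garland, I. Grojnowski, Affine Hecke algebras associated to Kac--Moody groups, arXiv:q-alg/9508019.

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, Residue construction of Hecke algebras, {\it Adv. Math.} {\bf 128} (1997), 1--19; arXiv:alg-geom/9512017.

[Gr] N. Grantcharov, Deformation theory of the double affine Hecke algebra of type $(C_n^\vee,C_n)$, arXiv:2606.29327.

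[HM] A. H\'ebert, D. Muthiah, Completed Iwahori--Hecke algebra for Kac--Moody groups over local fields, arXiv:2510.17559.

[Kl] D. Klyuev, Residue construction of quantized Coulomb branches, arXiv:2608.01379.

[KS] M. Kontsevich, Y. Soibelman, Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants, {\it Commun. Number Theory Phys.} {\bf 5} (2011).

[Lo] E. Looijenga, Invariant theory for generalized root systems, {\it Invent. Math.} {\bf 61} (1980).

[Ra] E. Rains, Elliptic double affine Hecke algebras, {\it SIGMA} {\bf 16} (2020), 111.

}
\end{document}
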